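# A viscoelastic law with memory by homogenisation of emulsions with freely evolving drops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We homogenise the incompressible two-phase Navier–Stokes equations with surface tension for an emulsion at fixed volume fraction. The drops have size $\varepsilon$, start from a locally periodic state of rest, and then move and deform freely. We transform the free boundary problem to a fixed periodic geometry, where we prove a stability estimate that is uniform in $\varepsilon$. The limit is a nonlinear viscoelastic fluid, whose stress is computed from a two-phase Stokes flow in a cell that deforms with the macroscopic motion. On every compact time interval on which the limit is smooth, the microscopic solutions exist for small $\varepsilon$ and their velocities converge uniformly with the sharp rate $\varepsilon$. The result holds in every dimension $d\ge2$ and for all ratios of the viscosities and densities.

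## 1. Introduction

An emulsion of two Newtonian liquids is not Newtonian. The flow stretches the drops, and surface tension returns the stored energy with a delay. For concentrated emulsions, this effect is commonly computed by following the drops in a periodic cell that deforms with the flow. To our knowledge, it has been an open problem to derive this model from the two-phase Navier–Stokes equations. The difficulty is that the microstructure is one of the unknowns: one has to control $O(\varepsilon^{-d})$ interacting free boundaries on a time interval independent of $\varepsilon$.

### Goal of this work

Let $d\ge2$, $\Omega=\mathbb R^d/\mathbb Z^d$ and $\varepsilon^{-1}\in\mathbb N$. The density $\rho$, the viscosity $\mu$ and the force $f$ take the values $\rho_+,\mu_+,f_+(t,x)$ in the drops and $\rho_-,\mu_-,f_-(t,x)$ outside. The interface $\Gamma_\varepsilon(t)$ has outer normal $n$, curvature $\kappa=\operatorname{div}_\Gamma n$ and normal velocity $V_n$. With $S_\varepsilon=2\mu e(u_\varepsilon)-p_\varepsilon I$, the microscopic problem reads

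$$
\begin{aligned}
&\rho(\partial_tu_\varepsilon+u_\varepsilon\cdot\nabla u_\varepsilon)-\operatorname{div}S_\varepsilon=f,\quad \operatorname{div}u_\varepsilon=0&&\text{in }\Omega\setminus\Gamma_\varepsilon(t),\\
&[\![u_\varepsilon]\!]=0,\quad [\![S_\varepsilon]\!]n=\varepsilon\sigma\kappa n,\quad V_n=u_\varepsilon\cdot n&&\text{on }\Gamma_\varepsilon(t),\\
&u_\varepsilon=0,\quad \Gamma_\varepsilon(t)=\Gamma_\varepsilon^{\rm in}&&\text{for }t\le0 .
\end{aligned}\tag{1.1}
$$

The scaling $\varepsilon\sigma$ balances capillary and viscous stresses. Hence, the change of shape of a drop stays of order one as $\varepsilon\to0$.

### Homogenisation result

The effective equations in $\Omega$ are

$$
\begin{aligned}
&\bar\rho(\partial_tu+u\cdot\nabla u)=\operatorname{div}\Sigma+\bar f,\qquad \operatorname{div}u=0,\qquad (\partial_t+u\cdot\nabla)\bar F=\nabla u\,\bar F,\\
&\Sigma=\int_{Y(t,x)}(2\mu e(v)-pI)\,dz+\sigma\int_{\Gamma(t,x)}(I-n\otimes n)\,dS,
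\end{aligned}\tag{1.2}
$$

with $u=0$ and $\bar F=I$ for $t\le 0$. Here, $Y(t,x)=\mathbb R^d/\bar F(t,x)\mathbb Z^d$ is the local cell, and $\bar\rho,\bar f$ are the cell averages of $\rho,f$. The triple $(v,p,\Gamma(t,x))$ solves the cell problem

$$
\begin{aligned}
&\operatorname{div}_z(2\mu e(v)-pI)=0,\quad\operatorname{div}_zv=0&&\text{in }Y(t,x)\setminus\Gamma(t,x),\\
&[\![v]\!]=0,\quad[\![2\mu e(v)-pI]\!]n=\sigma\kappa n,\quad V_n=v\cdot n&&\text{on }\Gamma(t,x),\\
&v-\nabla u(t,x)z\ \text{ and }\ p\ \text{ are }\bar F\mathbb Z^d\text{-periodic}.
\end{aligned}\tag{1.3}
$$

In (1.3), $V_n$ is measured along the trajectories of $u$. The cell average of $p$ acts as the macroscopic pressure.

Theorem 6.1 shows that (1.2)–(1.3) has a smooth solution up to a maximal time $T^*>0$. For every $T<T^*$ and small $\varepsilon$, problem (1.1) has a piecewise smooth solution up to time $T$, and
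$$\|u_\varepsilon-u\|_{L^\infty((0,T)\times\Omega)}\le C\varepsilon .$$
Moreover, (1.3) gives the shape of every single drop with relative error $O(\varepsilon)$. Neither the force nor the volume fraction has to be small. We do not treat walls, random arrangements of drops, or times beyond $T^*$.

### Homogenisation approach

Wiedemann and Peter [WP24] derived a Darcy law with memory for a prescribed evolution of the pores. They transform to a fixed periodic geometry, homogenise there and transform back; see also [Pet07, Wie23]. A Piola transformation makes their divergence constraint independent of time.

We follow this scheme with the unknown flow map as the transformation. In our scaling, the Piola transformation is not bounded on the energy space uniformly in $\varepsilon$. We replace it by a uniformly bounded family of operators that freezes two quantities: the divergence, and the normal displacement of each drop relative to its surroundings. The top-order capillary term then becomes part of the energy, and the growth rate of perturbations is independent of $\varepsilon$.

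This family is constructed like Kato's transport of subspaces [Kat50]. We conclude with a high-order expansion and a Nash–Moser iteration that tolerates powers of $\varepsilon^{-1}$, a strategy known from [TZ11].

### Literature overview

Taylor [Tay32] computed the viscosity of a dilute emulsion, and Oldroyd [Old53] found its elasticity. Nonlinear models were proposed in [FA70, DO91]. The stress formula in (1.2) is due to Batchelor [Bat70], and cell problems like (1.3) were simulated in [Poz93, LH96]. These works are formal or numerical.

The rigorous results on emulsions known to us take the geometry as given. Lipton and Vernescu [LV94] homogenised a stationary problem with spherical drops, and [BMT13, NV16] treat dilute regimes. For fixed $\varepsilon$, the local theory of two-phase flow is classical [PS16], but it gives no existence time that is uniform in $\varepsilon$.

Related limits concern compressible mixtures without surface tension [BH19, BZ26] and memory effects caused by elastic particles [CH26]. Microstructures coupled to the unknowns have been homogenised for spherical grains in reactive transport [GPPW24] and for a two-phase membrane problem [Ede26].

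### Organisation of this paper

Section 2 describes the geometry and the data. Section 3 transforms the micromodel and introduces its two-scale counterpart. Section 4 solves the linearisations of both problems, and Section 5 passes to the limit. Section 6 transforms the result back. Section 7 identifies the memory kernel of the limit near rest. The appendix contains the iteration scheme.

### Notations

We write $\nabla v=(\partial_jv_i)_{ij}$, $e(v)=\operatorname{sym}\nabla v$ and $\operatorname{Cof}F=(\det F)F^{-\top}$. The divergence acts on rows. The jump $[\![\cdot]\!]$ is the outer minus the inner trace. We set $Y=\mathbb R^d/\mathbb Z^d$, denote integration over $Y$ by $\langle\cdot\rangle$, and put $w^\varepsilon(t,x)=w(t,x,x/\varepsilon)$. *Piecewise smooth* means smooth in all variables up to the interface from either side. Constants $C,c>0$ do not depend on $\varepsilon$ unless we say so.

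## 2. The $\varepsilon$-scaled problem

### Geometry

Let $B_1,\dots,B_m$ be balls with disjoint closures in $(0,1)^d$, and let $\Gamma=\bigcup_i\partial B_i$. The reference interface is $\Gamma_\varepsilon=\varepsilon(\Gamma+\mathbb Z^d)\subset\Omega$. The initial positions and radii may vary on the macroscale.

**Assumption 2.1 (Initial geometry).** The map $\vartheta\in C^\infty(\Omega\times[0,1]^d;\mathbb R^d)$ satisfies $\vartheta(x,y)=y$ for $y$ near the boundary of the cube. Each $\vartheta(x,\cdot)$ is a diffeomorphism of the cube and maps $B_i$ onto a ball of radius $r_i(x)$.

The initial drops are the balls $\varepsilon(k+\vartheta(\varepsilon k,B_i))$, $k\in\mathbb Z^d$. Their boundaries form $\Gamma^{\rm in}_\varepsilon$. The initial interface in (1.3) is $\vartheta(x,\Gamma)$. For $y\in[0,1]^d$, we define

$$
\tilde\psi^{\rm in}(\varepsilon;x,y)=\vartheta(x-\varepsilon y,y)-y,\qquad p^{\rm in}(\varepsilon;x,y)=\sum_i\frac{\sigma(d-1)}{r_i(x-\varepsilon y)}\mathbf 1_{B_i}(y),\tag{2.1}
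$$

and we extend both periodically in $y$. Then, $\psi_\varepsilon^{\rm in}(x)=x+\varepsilon\tilde\psi^{\rm in}(\varepsilon;x,x/\varepsilon)$ maps $\Gamma_\varepsilon$ onto $\Gamma_\varepsilon^{\rm in}$. The Laplace pressure $p^{\rm in}(\varepsilon;x,x/\varepsilon)$ makes this configuration an equilibrium.

### Assumptions on the data

**Assumption 2.2 (Data).** The constants $\rho_\pm,\mu_\pm,\sigma$ are positive. The forces $f_\pm\in C^\infty(\mathbb R\times\Omega;\mathbb R^d)$ vanish for $t\le0$.

We work on time intervals $[-1,T]$ with $T\ge0$. Pressures are determined up to a function of $t$.

## 3. Transformation of the micromodel

Let $\psi_\varepsilon$ be the flow of $u_\varepsilon$ with $\psi_\varepsilon=\psi_\varepsilon^{\rm in}$ for $t\le0$, and let $\hat p_\varepsilon=p_\varepsilon\circ\psi_\varepsilon$. We write the transformed problem and its two-scale counterpart, labelled $\varepsilon=0$, in a common notation.

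| | $\varepsilon>0$ | $\varepsilon=0$ |
|---|---|---|
| domain $G$ | $\Omega$ | $\Omega\times Y$ |
| interface $\gamma$ | $\Gamma_\varepsilon$ | $\Omega\times\Gamma$ |
| measure $d\varsigma$ on $\gamma$ | $\varepsilon\,dS$ | $dx\,dS(y)$ |
| vector field $\xi$ | $\xi=\bar\xi(x)$ | $\xi=(\bar\xi(x),\tilde\xi(x,y))$ |
| gradient $D\xi$ | $\nabla\xi$ | $\nabla_x\bar\xi+\nabla_y\tilde\xi$ |
| derivatives in $\lvert\cdot\rvert_k$ | $\partial_t,\ \nabla_y:=\varepsilon\nabla_x$ | $\partial_t,\nabla_x,\nabla_y$ |

Here, $|\cdot|_k$ is the piecewise $C^k$-norm formed with the listed derivatives.

A *state* is a piecewise smooth pair $U=(\psi,\hat p)$ such that $\psi$ is continuous, $\bar\psi-x$ is periodic and $J=\det F>0$, where $F=D\psi$. With the outer normal $\nu$ of the reference drops, we set

$$
\begin{gathered}
a=(\operatorname{Cof}F)\nu,\qquad n=a/|a|,\qquad \Pi=I-n\otimes n,\\
P=\big(2\mu\operatorname{sym}(\partial_tF\,F^{-1})-\hat pI\big)\operatorname{Cof}F,\qquad Q=\partial_F|a|=|a|\,\Pi F^{-\top}.
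\end{gathered}
$$

The quantities $a$ and $Q$ depend only on the tangential part of $F$, which does not jump. Moreover, $Q\nu=0$.

The *substitute problem* is to find a state that equals the state of rest given by (2.1) for $t\le0$ and satisfies

$$
\int_G J\big(\rho\,\partial_t^2\bar\psi-f(t,\bar\psi)\big)\cdot\bar\varphi+P:D\varphi\ +\ \sigma\int_\gamma Q:D\varphi\,d\varsigma=0,\qquad \partial_tJ=0\tag{3.1}
$$

for all $t$ and all smooth $\varphi$.

We record two facts about states. First, minors are null Lagrangians. Thus, $\int_GJ=1$. For $\varepsilon=0$ and $\bar F=\nabla\bar\psi$, we also have $\langle J\rangle=\det\bar F$ and $\langle\operatorname{Cof}F\rangle=\operatorname{Cof}\bar F$.

Second, $\bar\psi(t)$ is a bi-Lipschitz homeomorphism of $\Omega$. For $\varepsilon=0$, the map
$$\Theta(t,x,y)=\bar F(t,x)y+\tilde\psi(t,x,y)$$
is a bi-Lipschitz homeomorphism from $Y$ onto $\mathbb R^d/\bar F\mathbb Z^d$. Indeed, the two traces of $F$ differ by a matrix of rank at most one, so all their convex combinations have positive determinant. The maps are therefore locally bi-Lipschitz. They are coverings homotopic to a linear isomorphism of tori, and hence bijective.

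For $\varepsilon>0$, a change of variables now shows that (3.1) is equivalent to (1.1) for piecewise smooth solutions. Here one uses $\int_{\Gamma_\varepsilon(t)}\kappa n\cdot\varphi=\int_{\Gamma_\varepsilon(t)}\Pi:\nabla\varphi$.

We abbreviate (3.1) by $\Phi_\varepsilon(U)=0$. After integration by parts, its first expression takes the form

$$
\int_Gg_1\cdot\varphi+\int_\gamma g_2\cdot\varphi\,d\varsigma\quad(\varepsilon>0),\qquad
\int_\Omega g_0\cdot\bar\varphi+\int_Gg_1\cdot\tilde\varphi+\int_\gamma g_2\cdot\tilde\varphi\,d\varsigma\quad(\varepsilon=0).
$$

The second expression is $g_3=\partial_tJ$. A *residual* is a piecewise smooth tuple $g=(g_i)$ of this kind with $\int_Gg_3=0$ and, if $\varepsilon=0$, with $\langle g_1\rangle+\int_\Gamma g_2\,dS=0$. The map $\Phi_\varepsilon$ sends states to residuals and contains at most three derivatives.

A *perturbation* is a piecewise smooth periodic pair $V=(\xi,q)$ that vanishes for $t\le0$ and has continuous $\xi$. It is *normalised* if $\int_Gq=0$ and, for $\varepsilon=0$, $\langle\tilde\xi\rangle=0$. We put
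$$\omega=\xi/\varepsilon\quad(\varepsilon>0),\qquad\omega=\tilde\xi\quad(\varepsilon=0),\qquad |V|_k=|(\bar\xi,\omega,q)|_k .$$
In estimates, negative powers of $\varepsilon$ are to be read as $1$ if $\varepsilon=0$.

## 4. Existence and a-priori estimates for the linearised problems

For a state $U$, let $\mathfrak c=(\bar\psi-x,F,\hat p)$.

**Theorem 4.1 (Solution of the linearised problems).** *Let $\varepsilon\ge0$, and let $U$ be a state on $[-1,T]$ with $T\le C_0$, $J\ge1/C_0$ and $|\mathfrak c|_8\le C_0$. For every residual $g$ that vanishes for $t\le0$, there is a unique normalised perturbation $V$ with $\Phi_\varepsilon'(U)V=g$. With $r_1=d+13$, it satisfies*

$$|V|_k\le C_k\,\varepsilon^{-1-d/2}\big(|g|_{k+r_1}+|\mathfrak c|_{k+r_1}|g|_8\big),\qquad k\ge0.\tag{4.1}$$

*The constant $C_k$ depends only on $k$, $C_0$, $\Gamma$, the material constants and bounds for finitely many derivatives of $f$.*

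We start with an abstract result. Its parameter $s$ will account for translations in $x$, and $\Lambda$ measures the cost of one derivative.

**Proposition 4.2 (Evolution with moving constraints).** *Let $\mathcal V,\mathcal H,\mathcal Q$ and $\mathcal S_1\hookrightarrow\mathcal S$ be separable Hilbert spaces. Let the following objects depend smoothly on $(t,s)\in[-1,T]\times[0,1]$:*

- *bounded operators $R:\mathcal V\to\mathcal H$ and $\mathcal C=(B,N):\mathcal V\to\mathcal Q\times\mathcal S$;*
- *bounded bilinear forms $\mathfrak a,\mathfrak b$ on $\mathcal V$ and a bounded symmetric form $\mathfrak k$ on $\mathcal S_1$;*
- *data $\ell\in\mathcal V'$ and $\hat g\in\mathcal Q$ that vanish for $t\le0$.*

*Let $\Lambda\ge1$ and $K\ge2$, and assume:*

- **(H1)** *each of these objects $X$ satisfies $\|\partial^\beta_{t,s} X\|\le C_1\Lambda^{(|\beta|-4)_+}$ for $|\beta|\le K+4$;*
- **(H2)** *$\mathfrak a(\xi,\xi)+\|R\xi\|^2\ge\|\xi\|^2/C_1$ and $\mathfrak k(h,h)\ge\|h\|_{\mathcal S_1}^2/C_1$;*
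- **(H3)** *$\mathcal C$ has a right inverse of norm at most $C_1$.*

*Then, there is a unique smooth $(\xi,q)$ with values in $\mathcal V\times\mathcal Q$ that vanishes for $t\le 0$, has $N\xi$ smooth in $\mathcal S_1$, and satisfies $B\xi=\hat g$ and*

$$(R\partial_t^2\xi,R\varphi)+\mathfrak a(\partial_t\xi,\varphi)+\mathfrak b(\xi,\varphi)+\mathfrak k(N\xi,N\varphi)-(q,B\varphi)=\ell(\varphi)\tag{4.2}$$

*whenever $N\varphi\in\mathcal S_1$. The functional $\mathfrak k(N\xi,\cdot)$ extends to a smooth family $\lambda\in\mathcal S'$, and*

$$\|\partial^\beta\xi\|+\|\partial^\beta q\|+\|\partial^\beta\lambda\|\le C(C_1,K,T)\,\Lambda^{|\beta|+2},\qquad|\beta|\le K-2.\tag{4.3}$$

*Proof.* **Step 1: freezing the constraints.** By (H3), the operators $(\mathcal C\mathcal C^*)^{-1}$ and $\mathcal C^\dagger=\mathcal C^*(\mathcal C\mathcal C^*)^{-1}$ are bounded in terms of $C_1$. Define $\mathcal U(t,s)$ by $\mathcal U(0,0)=\mathrm{Id}$ and
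$$\partial_s\mathcal U=-\mathcal C^\dagger(\partial_s\mathcal C)\,\mathcal U\ \text{ at }t=0,\qquad\partial_t\mathcal U=-\mathcal C^\dagger(\partial_t\mathcal C)\,\mathcal U .$$
Then, $\|\mathcal U^{\pm1}\|\le C$, and $\mathcal C\mathcal U=\mathcal C(0,0)=:(B_0,N_0)$ is constant.

Let $\mathcal W=\{\chi\in\ker B_0:N_0\chi\in\mathcal S_1\}$. We substitute $\xi=\mathcal U\eta+\mathcal C^\dagger(\hat g,0)$ and $\varphi=\mathcal U\chi$ with $\eta,\chi\in\mathcal W$. This gives

$$\mathfrak m(\partial_t^2\eta,\chi)+\tilde{\mathfrak a}(\partial_t\eta,\chi)+\tilde{\mathfrak b}(\eta,\chi)+\mathfrak k(N_0\eta,N_0\chi)=\tilde\ell(\chi),\tag{4.4}$$

where, with $\tilde R=R\,\mathcal U$,
$$\mathfrak m(\eta,\chi)=(\tilde R\eta,\tilde R\chi),\qquad\tilde{\mathfrak a}(\eta,\chi)=\mathfrak a(\mathcal U\eta,\mathcal U\chi)+2(R\,\partial_t\mathcal U\eta,\tilde R\chi).$$
The form $\tilde{\mathfrak b}$ and the functional $\tilde\ell$ are bounded on $\mathcal V$. In the norm of $\mathcal V$, we have

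$$\tilde{\mathfrak a}(\chi,\chi)\ge c\|\chi\|^2-C\|\tilde R\chi\|^2,\qquad|\partial_t\mathfrak m(\chi,\chi)|\le C\|\tilde R\chi\|\,\|\chi\|.\tag{4.5}$$

The function $j\mapsto(j-i)_+$ is superadditive. Hence, the Leibniz rule and Gronwall's lemma give $\|\partial^\beta\mathcal U\|\le C\Lambda^{(|\beta|-3)_+}$ for $|\beta|\le K+3$. All coefficients of (4.4) therefore obey the bound $C\Lambda^{(|\beta|-1)_+}$ for $|\beta|\le K+1$.

**Step 2: energy estimates.** We solve (4.4) by a Galerkin scheme in $\mathcal W$ with $\eta=0$ for $t\le 0$. Since $\mathfrak m$ may be degenerate, we add $i^{-1}(\partial_t^2\eta,\chi)_{\mathcal V}$ at the $i$-th level. This term only adds a non-negative quantity to the energies, and we omit it. Let
$$\eta_\beta=\partial^\beta\eta,\qquad E_\beta=\|\tilde R\partial_t\eta_\beta\|^2+\|\eta_\beta\|^2+\|N_0\eta_\beta\|_{\mathcal S_1}^2 .$$
We claim that

$$\sup_tE_\beta+\int_0^T\|\partial_t\eta_\beta\|^2\,dt\le C\Lambda^{2|\beta|},\qquad|\beta|\le K.\tag{4.6}$$

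We use induction on $|\beta|$ and, for fixed $|\beta|$, on the number of $s$-derivatives. If $\beta$ contains $j$ time derivatives, then
$$\mathfrak m(\partial_t^2\eta_\beta,\chi)+(\tilde{\mathfrak a}+j\partial_t\mathfrak m)(\partial_t\eta_\beta,\chi)+\tilde{\mathfrak b}(\eta_\beta,\chi)+\mathfrak k(N_0\eta_\beta,N_0\chi)=\ell_\beta(\chi)-k_\beta(N_0\chi).$$
Here, $k_\beta=\sum_{0\ne\alpha\le\beta}\binom\beta\alpha\partial^\alpha\mathfrak k(N_0\eta_{\beta-\alpha},\cdot)$, and $\ell_\beta$ collects $\partial^\beta\tilde\ell$ and the remaining commutators. The induction hypothesis yields
$$\|\ell_\beta\|_{L^2(0,T;\mathcal V')}+\sup_t\|k_\beta\|_{\mathcal S_1'}\le C\Lambda^{|\beta|},\qquad\|\partial_tk_\beta\|_{\mathcal S_1'}\le C\big(\Lambda^{|\beta|}+E_\beta^{1/2}\big).$$
We take $\chi=\partial_t\eta_\beta$ and integrate the term with $k_\beta$ by parts in time. By (4.5) and Young's inequality,
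$$E_\beta(t)+\int_0^t\|\partial_t\eta_\beta\|^2\le C\Lambda^{2|\beta|}+C\int_0^tE_\beta .$$
Gronwall's lemma proves (4.6).

The same argument bounds derivatives of any order uniformly in the Galerkin level. We obtain a smooth $\mathcal W$-valued solution in the limit. The estimate for $\beta=0$ with zero data gives uniqueness.

**Step 3: the multipliers.** The functional
$$\ell_*=\ell-(R\partial_t^2\xi,R\,\cdot)-\mathfrak a(\partial_t\xi,\cdot)-\mathfrak b(\xi,\cdot)$$
vanishes on $\ker\mathcal C$. Hence, $\ell_*(\varphi)=-(q,B\varphi)+\lambda(N\varphi)$ with $(-q,\lambda)=\ell_*\circ\mathcal C^\dagger$. Testing with $\varphi=\mathcal C^\dagger(0,h)$ for $h\in\mathcal S_1$ shows that $\lambda(h)=\mathfrak k(N\xi,h)$. This gives (4.2), and (4.3) follows from (4.6). ∎

We now choose the spaces. Let $\mathcal V=H^1(\Omega)^d$ for $\varepsilon>0$. For $\varepsilon=0$, let $\mathcal V$ consist of the pairs in $H^1(\Omega)^d\times L^2(\Omega;H^1(Y))^d$ with $\langle\tilde\xi\rangle=0$. In both cases, $\|\xi\|^2=\|\bar\xi\|_{L^2}^2+\|D\xi\|^2_{L^2}$. Let $\mathcal H=L^2(G)^d$, let $\mathcal Q$ be the functions in $L^2(G)$ with mean zero, and put
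$$R\xi=\sqrt{\rho J}\,\bar\xi,\qquad B\xi=\operatorname{Cof}F:D\xi,\qquad\mathfrak a(\xi,\varphi)=\int_G2\mu J\operatorname{sym}(D\xi F^{-1}):\operatorname{sym}(D\varphi F^{-1}).$$

The operator $N$ must ignore translations of a whole cell, since these would cost a factor $\varepsilon^{-1}$. Fix slightly larger concentric balls $B_i'$ with disjoint closures in $(0,1)^d$. For $y\in(0,1)^d$, define
$$\xi^\sharp(x,y)=\begin{cases}\varepsilon^{-1}\xi(\varepsilon\lfloor x/\varepsilon\rfloor+\varepsilon y)-c(x),&\varepsilon>0,\\ \nabla\bar\xi(x)y+\tilde\xi(x,y)-c(x),&\varepsilon=0,\end{cases}$$
where $c(x)$ makes the mean over $(0,1)^d\setminus\bigcup_iB_i'$ vanish.

For $\varepsilon>0$, we likewise regard the coefficients as functions of $(x,y)$ by evaluating them at $\varepsilon\lfloor x/\varepsilon\rfloor+\varepsilon y$. In both cases, $d\varsigma$ then becomes $dx\,dS(y)$ and $\nabla_y\xi^\sharp=D\xi$. Poincaré's inequality gives

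$$\|\xi^\sharp\|_{L^2(\Omega;H^1((0,1)^d))}\le C\|D\xi\|_{L^2}.\tag{4.7}$$

Let $\mathcal S=L^2(\Omega;H^{1/2}(\Gamma))$ and $\mathcal S_1=L^2(\Omega;H^1(\Gamma))$, both modulo functions that are locally constant in $y$. For $\varepsilon>0$, we keep only the functions that are constant in $x$ on each cell. We set
$$N\xi=\xi^\sharp\cdot a .$$
In the following lemmas, $U$ is as in Theorem 4.1.

**Lemma 4.3 (Korn inequality).** *We have $\mathfrak a(\xi,\xi)\ge c\|D\xi\|_{L^2}^2$ on $\mathcal V$.*

*Proof.* Let $\xi$ be smooth and $L=D\xi F^{-1}$. The integral $\int_G\det(F+sD\xi)$ is independent of $s$. Its second derivative gives $\int_GJ\operatorname{tr}(L^2)=\int_GJ(\operatorname{tr}L)^2\ge0$. Hence, $\int_G2J|\operatorname{sym}L|^2\ge\int_GJ|L|^2$. We conclude by density. ∎

**Lemma 4.4 (Uniform right inverse).** *The operator $(B,N):\mathcal V\to\mathcal Q\times\mathcal S$ has a right inverse that is bounded uniformly in $\varepsilon$ and $t$.*

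*Proof.* It suffices to invert $B$, and to invert $N$ on $\ker B$.

Let $g\in\mathcal Q$. For $\varepsilon>0$, the function $(g/J)\circ\psi^{-1}$ has mean zero. The field
$$\xi=\big(\nabla\Delta^{-1}[(g/J)\circ\psi^{-1}]\big)\circ\psi$$
satisfies $B\xi=g$ and $\|\xi\|\le C\|g\|$. For $\varepsilon=0$, we first solve $\operatorname{Cof}\bar F:\nabla\bar\xi=\langle g\rangle$ in this way. Then, $g-\operatorname{Cof}F:\nabla\bar\xi$ has mean zero in $y$. The same construction with $\Theta(t,x,\cdot)$ gives $\tilde\xi$.

Now let $h\in\mathcal S$, represented with mean zero on each $\partial B_i$. We extend $ha/|a|^2$ boundedly to $w(x,\cdot)\in H_0^1(\bigcup_iB_i')^d$. The Piola identity gives
$$\operatorname{Cof}F:\nabla_yw=\operatorname{div}_y((\operatorname{Cof}F)^\top w).$$
This function has mean zero in each of the sets $B_i$ and $B_i'\setminus\overline{B_i}$. On each of them, Bogovskii's operator gives $\zeta\in H_0^1$ with $\operatorname{div}_y\zeta=\operatorname{Cof}F:\nabla_yw$.

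We set $\xi^\sharp=w-J^{-1}F\zeta$, which vanishes outside $\bigcup_iB_i'$. It defines $\xi\in\mathcal V$ cell by cell, with $\bar\xi=0$ if $\varepsilon=0$. This field satisfies $B\xi=0$, $N\xi=h$ and $\|\xi\|\le C\|h\|_{\mathcal S}$. ∎

Let $\mathsf g$ be the metric that $F$ induces on $\Gamma$. We put
$$\mathsf k=\sigma|a|^{-1}\mathsf g^{-1},\qquad\mathfrak k(h,h')=\int_\Omega\int_\Gamma\mathsf k\nabla_\Gamma h\cdot\nabla_\Gamma h' .$$

**Lemma 4.5 (Linearised surface tension).** *For smooth fields $w,w'$ on $\Gamma$,*
$$\sigma\int_\Gamma\partial_FQ[\nabla_yw]:\nabla_yw'=\int_\Gamma\mathsf k\nabla_\Gamma(w\cdot a)\cdot\nabla_\Gamma(w'\cdot a)+\int_\Gamma\mathcal Rw\cdot w'.$$
*Here, $\mathcal R$ is a tangential differential operator of first order. Its coefficients are smooth functions of $y$, $F$ and the first two tangential derivatives of $F$. In particular, the last integral is bounded on $H^{1/2}(\Gamma)\times H^{1/2}(\Gamma)$.*

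*Proof.* Let $\delta_i$ be the components of the tangential gradient on the deformed surface. By the second variation formula for the area element [Sim83, §9],
$$\partial_FQ[\nabla_yw]:\nabla_yw'=|a|\Big(\mathsf g^{\alpha\beta}(n\cdot\partial_\alpha w)(n\cdot\partial_\beta w')+\sum_{i,j}(\delta_iw_i\,\delta_jw_j'-\delta_jw_i\,\delta_iw'_j)\Big).$$
In the first term, we insert $a\cdot\partial_\alpha w=\partial_\alpha(w\cdot a)-w\cdot\partial_\alpha a$, and likewise for $w'$. This gives the term with $\mathsf k$, together with terms in which at most one of $w,w'$ is differentiated.

Each summand of the second term has the form $A^{\alpha\beta}\partial_\alpha w_i\,\partial_\beta w'_j$ with an antisymmetric tensor $A$. When we integrate by parts on the closed surface $\Gamma$, the second derivatives of $w_i$ cancel. ∎

The last lemma is an elliptic estimate with a parameter. From now on, $H^s$ refers to the variable $y$, piecewise in the bulk, with integration over all of $G$ or $\gamma$. We put
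$$\|w\|_{s,\Lambda}=\|w\|_{H^s}+\Lambda^s\|w\|_{L^2},\qquad S(z,q)=2\mu\operatorname{sym}(\nabla_yzF^{-1})-qI .$$
The trace inequality holds in these norms uniformly in $\Lambda\ge1$ and $\varepsilon$.

**Lemma 4.6 (Stokes problem with prescribed normal velocity).** *Let $k\ge1$ and $|F|_j\le C\Lambda^j$ for $j\le k+2$. Let $z\in H^1$ with $[\![z]\!]=0$ and $q\in L^2$ be a weak solution of*
$$-\operatorname{div}_y(S(z,q)\operatorname{Cof}F)=f_1,\quad\operatorname{Cof}F:\nabla_yz=f_2,\quad z\cdot a=e_1,\quad\Pi[\![S(z,q)]\!]a=e_2 .$$
*Then,*
$$
\begin{aligned}
\|z\|_{k+1,\Lambda}+\|q\|_{k,\Lambda}\le C\big(&\|f_1\|_{k-1,\Lambda}+\|f_2\|_{k,\Lambda}+\|e_1\|_{k+\frac12,\Lambda}+\|e_2\|_{k-\frac12,\Lambda}\\
&+\Lambda\|z\|_{k,\Lambda}+\Lambda\|q\|_{k-1,\Lambda}\big).
\end{aligned}
$$

*Proof.* We cover the domain by balls of radius $c/\Lambda$ in $y$ with bounded overlap and rescale them to unit size. The rescaled $F$ is bounded in piecewise $C^{k+2}$. It therefore suffices to prove the local estimate for $\Lambda=1$ and to sum its squares.

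In the deformed coordinates, the equations form the Stokes system, so the interior estimate is classical. At the interface, we argue as for the slip condition [SŠ73]. We flatten the deformed interface, apply the Piola transformation of the flattening chart, and subtract an extension of $e_1$.

The velocity then lies in the space $\{z\in H^1:z_d=0\text{ on }y_d=0\}$, which is invariant under tangential translations. Korn's inequality gives coercivity. Nečas' inequality controls the pressure up to a constant in each half ball. Tangential difference quotients thus bound $k$ tangential derivatives of $(\nabla z,q)$ in $L^2$.

The normal derivatives follow inductively. We obtain those of $z_d$ from the divergence equation, and those of $z_1,\dots,z_{d-1}$ and $q$ from the momentum equation. ∎

*Proof of Theorem 4.1.* Fix the order $k_0$ at which (4.1) is to be proved. We may assume $|g|_8=1$. Set
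$$K=k_0+d+5,\qquad\Lambda^K=|\mathfrak c|_{8+K}+|g|_{8+K}.$$
By interpolation,

$$|\mathfrak c|_{8+j}+|g|_{8+j}\le C\Lambda^j,\qquad0\le j\le K.\tag{4.8}$$

We have to show that $|V|_{k_0}\le C\varepsilon^{-1-d/2}\Lambda^K$.

**Step 1: existence, uniqueness and slow derivatives.** We apply Lemma 4.5 to $\xi^\sharp$ and $\varphi^\sharp$. The equation $\Phi_\varepsilon'(U)V=g$ then takes the form (4.2), with $\hat g=\int_0^tg_3$ and
$$
\begin{aligned}
\mathfrak b(\xi,\varphi)={}&\int_G\Big((\rho\,\partial_t^2\bar\psi-f)B\xi-J\nabla f\,\bar\xi\Big)\cdot\bar\varphi+\partial_FP[D\xi]:D\varphi\\
&+\int_\Omega\int_\Gamma\mathcal R\xi^\sharp\cdot\varphi^\sharp .
\end{aligned}
$$
Hypothesis (H1) follows from (4.7), (4.8) and the trace inequality on each cell. Lemmas 4.3 and 4.4 give (H2) and (H3), the coercivity of $\mathfrak k$ being Poincaré's inequality on spheres. The constant $C_1$ is independent of $\varepsilon$.

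For $\varepsilon>0$, we let nothing depend on $s$. For $\varepsilon=0$, we translate the coefficients and data by $se_i$ in $x$. By uniqueness, the solution is translated as well. Thus, Proposition 4.2 gives a unique solution, and (4.3) bounds its derivatives in $t$ and, for $\varepsilon=0$, in $x$.

**Step 2: the equations in the fast variable.** Let $z=\partial_t\omega$ and $h=\omega\cdot a$. By Lemma 4.5, the following equations hold weakly:

$$
\begin{aligned}
-\operatorname{div}_y(S(z,q)\operatorname{Cof}F)&=\mathcal O_2\omega+g_1',\\
\operatorname{Cof}F:\nabla_yz&=-\partial_t\operatorname{Cof}F:\nabla_y\omega+g_3',\\
z\cdot a&=\partial_th-\omega\cdot\partial_ta,\\
-[\![S(z,q)]\!]a-\operatorname{div}_\Gamma(\mathsf k\nabla_\Gamma h)\,a&=\mathcal O_1\omega+g_2' .
\end{aligned}\tag{4.9}
$$

Here, $\mathcal O_j$ is a differential operator of order $j$ in $y$ whose coefficients are controlled by (4.8). The terms $g_i'$ contain the data. For $\varepsilon=0$, they also contain terms linear in $\nabla\bar\xi$ and $\partial_t\nabla\bar\xi$. For $\varepsilon>0$, the term $g_1'$ also contains $-\varepsilon^2\rho J\partial_tz$.

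We define
$$[w]_{s,j}=\max_{i\le j}\sup_t\Lambda^{-i}\|\partial_t^iw\|_{s,\Lambda},\qquad X_{k,j}=[\omega]_{k,j}+[z]_{k,j}+[q]_{k-1,j}+[h]_{k+\frac12,j}.$$

Proposition 4.2 gives $-\operatorname{div}_\Gamma(\mathsf k\nabla_\Gamma N\xi)=\lambda\in H^{-1/2}$. Elliptic regularity on $\Gamma$ and (4.3) yield $\|\partial_t^i(\xi^\sharp\cdot a)\|_{H^{3/2}}\le C\Lambda^{i+2}$. On each cell, $\omega-\xi^\sharp$ is affine in $y$, and its $L^2$-norm is at most $C\varepsilon^{-1}\|\xi\|$. Hence,

$$X_{1,j}\le C\varepsilon^{-1}\Lambda^4,\qquad j\le K-3.\tag{4.10}$$

**Step 3: trading a time derivative for a fast derivative.** We claim that

$$X_{k+1,j}\le C\Lambda X_{k,j+1}+C\Lambda^{k+4},\qquad k\ge1,\quad k+j\le K-3.\tag{4.11}$$

By (4.3) and (4.8), the right-hand side bounds
$$[g_1']_{k-1,j},\qquad [g_2']_{k-\frac12,j},\qquad [g'_3]_{k,j},\qquad [\partial_th]_{k+\frac12,j}.$$
The projection $\Pi$ removes the term with $\mathsf k$ from the last line of (4.9). Therefore, Lemma 4.6 gives
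$$\|z(t)\|_{k+1,\Lambda}+\|q(t)\|_{k,\Lambda}\le C\big(\|\omega(t)\|_{k+1,\Lambda}+\Lambda X_{k,1}+\Lambda^{k+4}\big).$$
Since $\omega=\int_0^tz$, Gronwall's lemma removes the first term on the right, provided that it is finite.

To see that it is finite, we fix $\varepsilon$. Consider the first three lines of (4.9) and the tangential part of the last. Keep only the terms with $\omega$ on the right, and add $z$ on the left of the first line. Denote the weak solution of this problem by $\mathcal K(t)\omega$.

It exists for every $\omega\in H^1$ without jump, by the Lax–Milgram lemma. Indeed, the terms $\mathcal O_j\omega$ come from a form that is bounded on $H^1$. The prescribed divergence and flux are compatible on every component, because
$$\partial_t\operatorname{Cof}F:\nabla_y\omega=\operatorname{div}_y((\partial_t\operatorname{Cof}F)^\top\omega).$$
By Lemma 4.6, $\mathcal K(t)$ is bounded on $H^1,\dots,H^{k+1}$ uniformly in $t$, and $z_*=z-\mathcal K\omega$ lies in $L^\infty_tH^{k+1}$. The linear equation $\partial_t\omega=\mathcal K\omega+z_*$ with zero initial value is uniquely solvable both in $H^1$ and in $H^{k+1}$. Thus, $\omega\in L^\infty_tH^{k+1}$.

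Next, we apply $\partial_t^i$ to (4.9) for $i=1,\dots,j$ in turn. The commutators and the terms $\partial_t^i\omega=\partial_t^{i-1}z$ are controlled by the previous values of $i$. Each derivative of a coefficient costs at most $\Lambda$. Lemma 4.6 therefore bounds $\omega$, $z$ and $q$ as claimed in (4.11).

Finally, we use the normal part of the last line of (4.9) and its time derivatives. The bound for $h$ follows from the trace inequality and the scaled elliptic estimate
$$\|h\|_{k+\frac32,\Lambda}\le C\big(\|\operatorname{div}_\Gamma(\mathsf k\nabla_\Gamma h)\|_{k-\frac12,\Lambda}+\Lambda\|h\|_{k+\frac12,\Lambda}\big).$$
This proves (4.11).

**Step 4: conclusion.** From (4.10) and (4.11), we obtain $X_{k,j}\le C\varepsilon^{-1}\Lambda^{k+3}$ for $k+j\le K-2$. For $\varepsilon=0$, mixed derivatives in $x$ and $y$ are bounded by the pure ones, by Fourier series in $x$ and interpolation in $y$.

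Hence, all derivatives of $(\bar\xi,\omega,q)$ up to order $K-4=k_0+d+1$ are bounded in $L^\infty_tL^2$ by $C\varepsilon^{-1}\Lambda^K$. The Sobolev embedding costs $d+1$ derivatives and a factor $\varepsilon^{-d/2}$. This proves (4.1). Since $k_0$ is arbitrary, $V$ is piecewise smooth. ∎

## 5. Homogenisation of the substitute problem

**Theorem 5.1 (Existence for the two-scale problem).** *For $\varepsilon=0$, problem (3.1) has a solution $U_0=(\bar\psi_0,\tilde\psi_0,\hat p_0)$ on a maximal interval $[-1,T^*)$ with $T^*>0$. There is $k_1=k_1(d)$ such that, for any given $T$, we have $T^*>T$ if $f_\pm$ are small enough in $C^{k_1}([0,T+1]\times\Omega)$.*

We write $F_0=\nabla_x\bar\psi_0+\nabla_y\tilde\psi_0$.

**Theorem 5.2 (Convergence for the substitute problem).** *Let $T<T^*$. There is $\varepsilon_0>0$ such that (3.1) has a solution $(\psi_\varepsilon,\hat p_\varepsilon)$ on $[-1,T]$ for all $0<\varepsilon\le\varepsilon_0$. If the pressure is fixed by $\int_\Omega(\hat p_\varepsilon-\hat p_0^\varepsilon)=0$, then, for every $k$,*

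$$|\psi_\varepsilon-\bar\psi_0|_k+|\nabla\psi_\varepsilon-F_0^\varepsilon|_k+|\hat p_\varepsilon-\hat p_0^\varepsilon|_k\le C_k\varepsilon.\tag{5.1}$$

The proofs rest on three lemmas.

**Lemma 5.3 (Uniqueness).** *For $\varepsilon\ge0$, solutions of (3.1) are unique up to adding a function of $t$ to $\hat p$ and, if $\varepsilon=0$, a function of $(t,x)$ to $\tilde\psi$.*

*Proof.* Here, constants may depend on $\varepsilon$ and on the solutions. Let $U$ and $U+V$ be solutions with $V$ normalised, and suppose that $V=0$ up to time $t_0\ge0$.

On $[-1,t_0+\tau]$ with small $\tau$, the residual $\Phi_\varepsilon'(U)V$ is a quadratic Taylor remainder. Theorem 4.1 and interpolation with a higher norm of $V$ give
$$|V|_0\le C|V|^2_{r_1+3}\le C|V|_0^{3/2},$$
with $C$ independent of $\tau$. Since $|V|_0\to0$ as $\tau\to0$, the perturbation $V$ vanishes beyond $t_0$. ∎

**Lemma 5.4 (Correction of approximate solutions).** *Let $r\ge r_1+5$ and $M=d+2$. Let $U$ be a state on $[-1,T]$ with $J\ge c$ and $|\mathfrak c|_k\le C_k$ for all $k$, and let $\Phi_\varepsilon(U)=0$ for $t\le0$. There is $C_*$, independent of $\varepsilon$, with the following property. If*
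$$\theta_0\ge C_*\varepsilon^{-3M}\quad\text{and}\quad|\Phi_\varepsilon(U)|_{r_1+1}\le\theta_0^{-4r-2},$$
*then $\Phi_\varepsilon(U+V)=0$ for a perturbation with $|V|_r\le C\theta_0^{-1}$. The constant $C_*$ depends on $f$ only through a bound in $C^{k_1}$, where $k_1=k_1(r,d)$.*

*Proof.* We first construct smoothing operators. Let $\mathsf d$ be a smooth periodic defining function of $\Gamma$ that is positive in the drops. By Seeley's extension theorem in $y$ and division by $\mathsf d$, we can write
$$\omega=\omega'+\max(\mathsf d,0)\,\omega'',\qquad q=q'+\mathbf 1_{\{\mathsf d>0\}}\,q''.$$
The new components are globally smooth, vanish for $t\le0$, and have $C^k$-norms at most $C_k|V|_{k+1}$. We take them, together with $\bar\xi$ if $\varepsilon=0$, as the unknowns.

Every sequence is the moment sequence of a Schwartz function supported in $[0,\infty)$ [Dur89]. Hence, there is a Schwartz kernel in time and space that is supported in $\{t\ge0\}$, has integral one, and has no higher moments. Convolution with its dilates preserves the vanishing for $t\le 0$, uses no values beyond $T$, and satisfies (A.1) uniformly in $\varepsilon$.

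We apply Lemma A.1 to $V\mapsto\Phi_\varepsilon(U+V)$ with $\|\cdot\|=|\cdot|_{r_1+1}$. On a ball $|V|_r\le\delta$ with $\delta$ independent of $\varepsilon$, Theorem 4.1 applies to $U+V$. The chain rule and interpolation give
$$|\Phi_\varepsilon(U+V)|_k\le C_k\varepsilon^{-1}(1+|V|_{k+3}).$$
They also bound the first two derivatives of $\Phi_\varepsilon$, from $|\cdot|_r$ to $\|\cdot\|$, by $C\varepsilon^{-1}$. Together with (4.1), this gives (A.2) with $H=C\varepsilon^{-M}$ and $H_k=C_k\varepsilon^{-M}$. ∎

**Lemma 5.5 (Approximate solutions).** *Let $T<T^*$ and $j\in\mathbb N$. For small $\varepsilon>0$, there are states $U_\varepsilon^j$ on $[-1,T]$ that equal the state of rest for $t\le0$, satisfy the bounds (5.1), and obey $|\Phi_\varepsilon(U_\varepsilon^j)|_k\le C_{j,k}\,\varepsilon^j$ for all $k$.*

*Proof.* Let $U=(\bar\psi,\tilde\psi,\hat p)$ be a two-scale state and $\varepsilon\neq0$ a small real parameter. We set
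$$\psi=\bar\psi+\varepsilon\tilde\psi,\qquad F=\nabla_x\bar\psi+\nabla_y\tilde\psi+\varepsilon\nabla_x\tilde\psi,$$
and form $J$, $P$ and $Q$ with this $F$. Consider the following measures in $y$:
$$\mathsf T=P\,dy+\sigma Q\,dS,\qquad\mathsf R=J\big(\rho\,\partial_t^2\psi-f(t,\psi)\big)dy-\operatorname{div}_x\mathsf T-\varepsilon^{-1}\operatorname{div}_y\mathsf T .$$
Since $Q\nu=0$, the distribution $\mathsf R$ is indeed a measure, with piecewise smooth bulk and surface densities. By the chain rule, these densities and $\partial_tJ$, evaluated at $y=x/\varepsilon$, form $\Phi_\varepsilon(\psi^\varepsilon,\hat p^\varepsilon)$.

The singular term of $\mathsf R$ has integral zero over $Y$. Therefore, the two-scale residual
$$\Psi(\varepsilon,U)=\big(\langle\mathsf R\rangle,\ \varepsilon(\mathsf R-\langle\mathsf R\rangle dy),\ \partial_tJ\big)$$
is smooth in $\varepsilon$ through $\varepsilon=0$, and $\Psi(0,\cdot)=\Phi_0$. Its last component has mean zero over $\Omega\times Y$, by the Piola identity for the commuting derivatives $\nabla_x+\varepsilon^{-1}\nabla_y$.

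Let $U^{\rm in}(\varepsilon)=(x,\tilde\psi^{\rm in},p^{\rm in})$ as in (2.1). Along each set $x=x_*+\varepsilon y$, it describes exact spheres with their Laplace pressures. Hence, $\Psi(\varepsilon,U^{\rm in}(\varepsilon))=0$ for $t\le0$. We start from
$$U^0(\varepsilon)=U_0+U^{\rm in}(\varepsilon)-U^{\rm in}(0),$$
for which $\Psi(\varepsilon,U^0(\varepsilon))=O(\varepsilon)$.

Suppose that $\Psi(\varepsilon,U^{j-1}(\varepsilon))=\varepsilon^jg+O(\varepsilon^{j+1})$ in every norm, and that this expression vanishes for $t\le0$. Then, $g$ is a residual that vanishes for $t\le0$. Theorem 4.1 provides $V_j$ with $\Phi_0'(U_0)V_j=-g$. For $U^j=U^{j-1}+\varepsilon^jV_j$, Taylor's formula gives $\Psi(\varepsilon,U^j(\varepsilon))=O(\varepsilon^{j+1})$.

Thus, $\mathsf R$ and $\partial_tJ$ are $O(\varepsilon^j)$. Evaluation at $y=x/\varepsilon$ gives $U_\varepsilon^j$. ∎

*Proof of Theorem 5.1.* The only non-zero component of $\Phi_0(U^{\rm in}(0))$ is $g_0=-\langle Jf\rangle$. If $f$ is small in $C^{k_1}$, Lemma 5.4 with $r=r_1+5$ gives a solution on $[-1,T+1]$.

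For general $f$, take a smooth cut-off $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Since $f$ vanishes to infinite order at $t=0$, the force $\chi(t/\tau)f$ tends to zero in every $C^k$ as $\tau\to0$. For small $\tau$, the corresponding solution solves (3.1) up to time $\tau$. By Lemma 5.3, normalised solutions fit together to a maximal one. ∎

*Proof of Theorem 5.2.* Fix $r\ge r_1+5$ and choose
$$\theta_0=\varepsilon^{-3M-1},\qquad j=(3M+1)(4r+2)+1 .$$
For small $\varepsilon$, Lemma 5.4 applies to $U_\varepsilon^j$. It gives a solution $U_\varepsilon^j+V$ with $|V|_r\le C\varepsilon$. This proves existence and (5.1) for $k<r$. Fixing the mean of the pressure only changes the constant.

We define $\varepsilon_0$ by the choice $r=r_1+5$. By Lemma 5.3, a larger $r$ gives the same solution. It excludes only finitely many further values of $\varepsilon$, which are absorbed into $C_k$. ∎

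## 6. Back-transformation of the two-scale system

Let $X=\bar\psi_0(t,x)$, and let $\Theta$ be the cell map of $U_0$. We define
$$
\begin{gathered}
u(t,X)=\partial_t\bar\psi_0(t,x),\qquad\bar F(t,X)=\nabla\bar\psi_0(t,x),\qquad\Gamma(t,X)=\Theta(t,x,\Gamma),\\
v(t,X,\Theta)=\partial_t\Theta,\qquad p(t,X,\Theta)=\hat p_0 .
\end{gathered}
$$
The freedom in $\tilde\psi_0$ only translates the pattern within the cell. It affects neither $u$ nor $\Sigma$.

**Theorem 6.1 (Homogenisation of emulsions).** *Let Assumptions 2.1 and 2.2 hold. The functions above solve (1.2)–(1.3) for $t<T^*$. For every $T<T^*$, there is $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, problem (1.1) has a unique piecewise smooth solution up to time $T$. In particular, no drops collide or break up. Uniformly in $t\le T$, the following hold.*

1. *$\|u_\varepsilon-u\|_{L^\infty(\Omega)}\le C\varepsilon$ and $\|\nabla u_\varepsilon\|_{L^\infty(\Omega)}\le C$.*
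2. *After a translation and a dilation by $\varepsilon^{-1}$, the drop $\psi_\varepsilon(t,\varepsilon(k+B_i))$ differs from the cell drop $\Theta(t,\varepsilon k,B_i)$ by at most $C_l\varepsilon$ in $C^l$. This holds for every $l$, uniformly in $k$ and $i$.*
3. *With the pressure fixed as in Theorem 5.2, every Lipschitz function $\phi$ satisfies*
$$\Big|\int_\Omega\phi\,S_\varepsilon+\varepsilon\sigma\int_{\Gamma_\varepsilon(t)}\phi\,(I-n\otimes n)\,dS-\int_\Omega\phi\,\Sigma\Big|\le C\varepsilon\|\phi\|_{W^{1,\infty}} .$$

*Proof.* We have $\nabla_zv=\partial_tF_0F_0^{-1}$. Hence, $\partial_tJ=0$ gives $\operatorname{div}_zv=0$. It also gives $\det\bar F=\langle J\rangle=1$, and thus $\operatorname{div}u=0$. The equation for $\bar F$ is the chain rule.

The field $v-\nabla u\,z=\partial_t\tilde\psi_0-\nabla u\,\tilde\psi_0$ is periodic, and the interface moves with $v$ by definition. Taking $\bar\varphi=0$ in (3.1) and changing variables by $\Theta$, we obtain the remaining equations of (1.3).

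Taking $\tilde\varphi=0$ gives
$$\bar\rho\,\partial_t^2\bar\psi_0-\bar f=\operatorname{div}_x\langle\mathsf T\rangle .$$
To identify the stress, we use Hill's classical averaging argument. We test the cell equation with $\tilde\varphi=A\tilde\psi_0$ for constant matrices $A$, which gives $\langle\mathsf T\nabla_y\tilde\psi_0^\top\rangle=0$. Therefore,
$$\Sigma=\langle\mathsf TF_0^\top\rangle=\langle\mathsf T\rangle\bar F^\top .$$
So $\langle\mathsf T\rangle=\Sigma\operatorname{Cof}\bar F$, and the Piola identity yields the momentum equation in (1.2).

Existence and uniqueness for (1.1) follow from Theorem 5.2 and Lemma 5.3. By (5.1),
$$|u_\varepsilon\circ\psi_\varepsilon-u\circ\psi_\varepsilon|\le|\partial_t\psi_\varepsilon-\partial_t\bar\psi_0|+\|\nabla u\|_\infty|\psi_\varepsilon-\bar\psi_0|\le C\varepsilon$$
and

$$\nabla u_\varepsilon\circ\psi_\varepsilon=(\partial_tF_0F_0^{-1})^\varepsilon+O(\varepsilon).\tag{6.1}$$

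This proves the first statement. For the second, the gradient of $y\mapsto\varepsilon^{-1}\psi_\varepsilon(t,\varepsilon k+\varepsilon y)$ equals $\nabla_y\Theta(t,\varepsilon k,y)+O(\varepsilon)$ in every $C^l(\overline{B_i})$.

For the third statement, we pull the microscopic integrals back by $\psi_\varepsilon$. Their densities become $PF^\top dx$ and $\sigma QF^\top d\varsigma$. We insert (5.1) and freeze the slow variable on each cell. This gives a Riemann sum for $\int_\Omega(\phi\circ\bar\psi_0)\langle\mathsf TF_0^\top\rangle=\int_\Omega\phi\Sigma$, with error $O(\varepsilon\|\phi\|_{W^{1,\infty}})$. ∎

**Remark 6.2 (Sharpness).** Suppose that $\nabla_zv\ne\nabla u$ at some point with $t\le T$. By (6.1), $\nabla(u_\varepsilon-u)$ then stays close to a fixed non-zero matrix on a ball of radius $c\varepsilon$. Hence, $\|u_\varepsilon-u\|_\infty\ge c\varepsilon$.

This happens whenever $\mu_+\ne\mu_-$ and $e(u)\ne0$ somewhere. Indeed, an affine $v$ would require $\Pi e(u)n=0$ for all unit vectors $n$, which forces the trace-free matrix $e(u)$ to vanish.

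## 7. A viscoelastic law with memory

We finally show that the limit has memory already in its linear response. We fix $x$ and work in the initial cell $Y$, whose drops are balls of radii $r_i$. Their boundary is again denoted by $\Gamma$.

For a symmetric trace-free matrix $E$, let $v_E$ minimise $\int_Y\mu|e(v)|^2$ among divergence-free fields with $v-Ez$ periodic. We define the instantaneous viscosity by
$$\mathbb ME:E'=\int_Y\mu\,e(v_E):e(v_{E'}).$$

**Proposition 7.1 (Memory kernel).** *The linearisation of (1.2)–(1.3) at rest has the deviatoric stress*
$$\Sigma^{\rm dev}(t)=2\mathbb M\,e(u)(t)+\int_0^t\mathbb G(t-s)\,e(u)(s)\,ds,\qquad\mathbb G(t)=\sum_{j\ge1}e^{-t/\tau_j}A_j\otimes A_j .$$
*Here, $\tau_1\ge\tau_2\ge\dots>0$, and the $A_j$ are symmetric trace-free matrices with $\sum_j|A_j|^2<\infty$. The tensor $\mathbb G(t)$ is positive definite for all $t\ge0$, unless $\mu_+/\mu_-$ lies in a discrete, possibly empty, subset of $(0,\infty)$ that does not contain $1$.*

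*Proof.* Let $\varphi$ be divergence-free with $\varphi-E'z$ periodic. The cell problem gives
$$\Sigma:E'=\int2\mu\,e(v):e(\varphi)+\sigma\int_{\Gamma(t,x)}\kappa\,\varphi\cdot n .$$
The flux of $\varphi$ through each drop boundary vanishes, so we may subtract $(d-1)/r_i$ from $\kappa$ there. A normal displacement $h$ changes $\kappa$ to first order by $\mathcal Jh=-\Delta_\Gamma h-(d-1)r_i^{-2}h$. Thus, the linearised relations are

$$\Sigma:E'=\int_Y2\mu\,e(v):e(\varphi)+\sigma\int_\Gamma\mathcal Jh\,\varphi\cdot n,\qquad\partial_th=v\cdot n.\tag{7.1}$$

The function $h$ has mean zero on each sphere, and $\mathcal J$ annihilates spherical harmonics of degree one. Only the projection $\mathcal Ph$ onto degrees at least two matters. We equip $\mathcal X=\mathcal PH^1(\Gamma)$ with the scalar product $(h,h')_{\mathcal X}=\sigma\int_\Gamma h'\mathcal Jh$.

For $h\in\mathcal X\cap H^{3/2}$, let $w_h$ be the periodic divergence-free field with
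$$\int_Y2\mu\,e(w_h):e(\varphi)=-\sigma\int_\Gamma\mathcal Jh\,\varphi\cdot n$$
for all periodic divergence-free $\varphi$. As in Lemma 4.4, the normal traces of these $\varphi$ are all $H^{1/2}$-functions with mean zero on each sphere. Therefore, the symmetric form
$$\int_Y2\mu\,e(w_h):e(w_{h'})=-\sigma\int_\Gamma\mathcal Jh'\,w_h\cdot n$$
defines a norm equivalent to that of $H^{3/2}$. It generates a positive self-adjoint operator $\mathcal A$ on $\mathcal X$ with compact resolvent. Let $1/\tau_j$ be its eigenvalues and $h_j$ its orthonormal eigenfunctions.

Put $E(t)=e(u)(t)$ and $b_E=\mathcal P(v_E\cdot n)$. By (7.1) with $E'=0$, we have $v=v_E+w_{\mathcal Ph}$ up to a rigid motion. Hence,
$$\partial_t\mathcal Ph+\mathcal A\mathcal Ph=b_{E(t)} .$$
With $\varphi=v_{E'}$, equation (7.1) becomes
$$\Sigma:E'=2\mathbb ME:E'+(\mathcal Ph,b_{E'})_{\mathcal X}.$$
Duhamel's formula gives the asserted law with $A_j:E=(b_E,h_j)_{\mathcal X}$.

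The kernel is positive definite exactly when $E\mapsto b_E$ is injective. For $\mu_+=\mu_-$, we have $v_E=Ez$ and $b_E=r_i\,n\cdot En$, so injectivity holds. The Stokes transmission operator is an isomorphism on piecewise $H^2\times H^1$ modulo constants, and it depends affinely on $\mu_\pm$. The Gram determinant of $E\mapsto b_E$ is therefore real-analytic in $\mu_+/\mu_-$, and its zeros are discrete. ∎

This law extends Oldroyd's dilute formula [Old53], which has a single relaxation time, to fixed volume fraction.

## Appendix A. A Nash–Moser scheme with explicit constants

The following scheme is standard; see [SR89, TZ11]. We include the proof because the dependence on $H$ matters.

Let $\mathcal E$ be a Fréchet space with increasing norms $|\cdot|_k$ that satisfy the usual interpolation inequalities. Let $\mathsf S_\theta$, $\theta\ge1$, be linear operators on $\mathcal E$ with

$$|\mathsf S_\theta V|_l\le C_{k,l}\theta^{l-k}|V|_k\quad(l\ge k),\qquad|V-\mathsf S_\theta V|_l\le C_{k,l}\theta^{l-k}|V|_k\quad(l\le k).\tag{A.1}$$

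**Lemma A.1.** *Let $\Phi$ map the ball $\{|V|_r\le\delta\}\subset\mathcal E$ into a normed space. Suppose that, for each $V$ in this ball, there is $Z\in\mathcal E$ with $\Phi'(V)Z=-\Phi(V)$, and that*

$$
\begin{gathered}
|Z|_0\le H\|\Phi(V)\|,\qquad|Z|_k\le H_k(1+|V|_{k+r})\quad(k\ge0),\\
\|\Phi'(V)W\|\le H|W|_r,\qquad\|\Phi(V+W)-\Phi(V)-\Phi'(V)W\|\le H|W|_r^2,
\end{gathered}\tag{A.2}
$$

*the last estimate whenever $V+W$ lies in the ball. Let $H\ge\max(1,H_{9r+6})$. There is $C_*$, depending only on $r$, $\delta$ and (A.1), with the following property. If $\theta_0\ge C_*H^3$ and $\|\Phi(0)\|\le\theta_0^{-4r-2}$, then $\Phi$ has a zero $V\in\mathcal E$ with $|V|_r\le2\theta_0^{-1}$.*

*Proof.* Set $V_0=0$, $\theta_{n+1}=\theta_n^{3/2}$ and $V_{n+1}=V_n+\mathsf S_{\theta_n}Z_n$, where $Z_n$ belongs to $V_n$. We show inductively that
$$\|\Phi(V_n)\|\le\theta_n^{-4r-2},\qquad1+|V_n|_{10r+6}\le\theta_n^{2r+2}.$$
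These bounds imply $|V_{n+1}-V_n|_r\le CH\theta_n^{-3r-2}\le\theta_n^{-1}$. For large $C_*$, all iterates thus satisfy $|V_n|_r\le2\theta_0^{-1}\le\delta$. Moreover,
$$1+|V_{n+1}|_{10r+6}\le CH\theta_n^{3r+2}\le\theta_{n+1}^{2r+2}$$
and
$$\|\Phi(V_{n+1})\|\le H|Z_n-\mathsf S_{\theta_n}Z_n|_r+H|\mathsf S_{\theta_n}Z_n|_r^2\le CH^3\theta_n^{-6r-4}\le\theta_{n+1}^{-4r-2}.$$
This completes the induction.

For every $k$, we have $1+|V_{n+1}|_{k+r}\le C_k\theta_n^r(1+|V_n|_{k+r})$, where $C_k$ may now depend on $H_k$. Since eventually $C_k\le\theta_n$, it follows that $|V_n|_{k+r}\le C_k'\theta_n^{2r+2}$, with an exponent independent of $k$. Interpolating with $|V_{n+1}-V_n|_r\le\theta_n^{-1}$, we see that $(V_n)$ converges in every norm. Its limit is the required zero. ∎
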